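# On the Power of Semidefinite Relaxations for Planted Clique

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study arbitrary semidefinite relaxations of the clique problem on the random graph $\mathscr G(n,1/2)$. We prove that a relaxation of size $r\ge n$, symmetric or not, almost never certifies with margin greater than $1/r$ that the graph has no clique of size $\sqrt n\,2^{-25\sqrt{\log r}}$. Hence, for each fixed $\epsilon>0$, refuting cliques of size $n^{1/2-\epsilon}$ takes size $n^{\Omega(\log n)}$. Both the threshold and the size bound are optimal. Bounds of this kind were known for the Lovász–Schrijver and Lasserre hierarchies, and Atserias, Dawar and Ochremiak showed that extending them to all symmetric linear programs would separate P from NP. Our extension to all relaxations is unconditional. It rests on a dimension-free lemma that turns low-degree moment calculations into lower bounds for semidefinite lifts. As a second application we obtain weakly exponential lower bounds for optimizing a random cubic form.

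## 1 Introduction

A convex relaxation replaces the solutions of a combinatorial problem by a convex set that contains them and has a short description, usually with auxiliary variables. Yannakakis [20] proved the first exponential lower bounds for such descriptions, assuming that they are linear and symmetric. Both assumptions have since been removed for many worst-case problems. Much less is known about what relaxations can do on random instances.

The standard test case is the planted clique problem. The largest clique of $G\sim\mathscr G(n,1/2)$ has about $2\log n$ vertices. In the *refutation* version of the problem we must certify, for most such $G$, that there is no clique of a given size $k$. An eigenvalue computation does this when $k\ge4\sqrt n$, and exhaustive search does it in time $n^{O(\log n)}$ for all $k\ge3\log n$. It is conjectured that polynomial time does not suffice when $k=n^{1/2-\epsilon}$. The main evidence comes from lower bounds for hierarchies. Feige and Krauthgamer [8] proved one for the Lovász–Schrijver hierarchy. Barak, Hopkins, Kelner, Kothari, Moitra and Potechin [2] proved one for the Lasserre hierarchy, and Pang [18] strengthened it.

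These hierarchies produce symmetric programs, so one might hope to extend the bounds to all symmetric programs. Atserias, Dawar and Ochremiak [1] found an obstacle. They showed that any polynomial-time algorithm for the decision version of planted clique can be turned into a family of polynomial-size symmetric linear programs that recognize graphs. A lower bound for that class would therefore separate P from NP. This leaves open whether the known bounds reflect a weakness of particular hierarchies or of convex relaxation as a method.

We show that it is a weakness of the method. Let $K$ be any convex set that contains the edge-incidence vectors of all $k$-cliques on $[n]$ and is a projection of a semidefinite program of size $r\ge n$. It refutes a graph $G$ with margin $\delta$ if every point of $K$ puts weight at least $\delta$ on the non-edges of $G$. Our main result, Theorem 1, says that if
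$$k\le \sqrt n\;2^{-25\sqrt{\log r}},$$
then at most a $1/r$ fraction of all graphs are refuted with margin greater than $1/r$. In particular, every polynomial-size semidefinite relaxation of maximum clique has value at least $n^{1/2-o(1)}$ on almost all graphs. Nothing is assumed about symmetry, about the coefficients, or about how the program is found.

There is no conflict with [1]. A program that simulates an algorithm may use its input non-monotonically and may reject by an exponentially small margin, and our theorem does not cover such programs. The trade-off between $k$ and $r$ is the one obtained in [2] for the Lasserre hierarchy, up to the constant. One difference should be stated. The solutions in [2, 18] satisfy the non-edge constraints exactly, whereas ours satisfy them up to an error that can be taken to be $n^{-\Omega(\log n)}$.

Earlier bounds for arbitrary relaxations mostly concern the worst case. For clique, linear programs were treated by Braun, Fiorini, Pokutta and Steurer [4] and by Braverman and Moitra [5]. Lee, Raghavendra and Steurer [15] gave the first superpolynomial bounds for semidefinite relaxations of explicit problems. They place a small hard instance on a few of the variables, which gives no information about a random graph on all $n$ vertices. Exponential semidefinite bounds have recently been obtained for the matching polytope [17] and for constraint satisfaction [14]. On random instances, Brown-Cohen and Raghavendra [7] proved bounds for linear relaxations of constraint satisfaction problems, and Błasiok and Meierhöfer [3] proved bounds for monotone circuits that separate cliques from $\mathscr G(n,1/2)$. We know of no earlier superpolynomial bound for arbitrary semidefinite relaxations of clique on $\mathscr G(n,1/2)$.

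The proof tests a supposed refutation against the truncated likelihood ratio of the planted distribution. This is the *pseudo-calibration* of [2], where the hard step is to prove positivity. We obtain approximate positivity from a general fact. If a function with positive semidefinite values is averaged over everything outside a small random set of vertices, then the result is extremely close to a sum of squares of low degree. To find the squares we take a square root, average it slightly, subtract its square, and repeat. A matrix inequality shows that the remainder shrinks geometrically, whatever the order of the matrices. No analysis of random graph matrices is needed.

The plan of approximating semidefinite factors by low-degree squares is due to Lee, Raghavendra and Steurer. Its combination with subsampling in planted problems is due to Hopkins, Kothari, Potechin, Raghavendra, Schramm and Steurer [11], who used it to compare the Lasserre hierarchy with spectral algorithms. We prove our approximation from scratch. We have not compared the argument with those of [14, 17], where a related approximation may occur.

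Section 2 fixes notation. Section 3 proves the general lemma, and Section 4 applies it to the planted distribution. Section 5 derives the main theorem, shows that it is optimal, and gives the application to random cubic forms.

## 2 Preliminaries

Logarithms are to base 2. Matrices are real and square, and $\|X\|$ is the Frobenius norm. We write $X\succeq0$, and call $X$ *psd*, if $X$ is symmetric and positive semidefinite. For psd $X$ we have $\|X\|\le\operatorname{Tr}X$. If $0\preceq X\preceq Y$, then $\|X\|\le\|Y\|$, because $\|Y\|^2-\|X\|^2=\operatorname{Tr}((Y-X)(Y+X))$.

### 2.1 Lifts and factorizations

A set $K\subseteq\mathbb R^m$ has a *lift of size $r$* if
$$K=\pi(\{z\in\mathbb R^N:\Lambda(z)\succeq0\}),$$
where $\pi$ is affine and $\Lambda$ is an affine map into the symmetric matrices of order at most $r$. Linear programs with $r$ inequalities are the diagonal case. Taking an affine image of $K$, or intersecting it with an affine subspace, does not increase the size.

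The next lemma is known. It combines the factorization theorem of [9, 10] with a rescaling in the manner of [6]. We include the proof.

**Lemma 1.** *Let $K$ have a lift of size $r$. Let $(y^s)$ be a finite non-empty family of points of $K$. Let $(f_G)$ be a family of affine functions that are non-negative on $K$ and satisfy $f_G(y^s)\le\Delta$. Then there are psd matrices $A(s)$ and $B(G)$ with*
$$f_G(y^s)=\operatorname{Tr}(A(s)B(G)),\qquad \operatorname{Tr}A(s)\le r+1,\qquad \operatorname{Tr}B(G)\le\Delta .$$

*Proof.* Let $P=\{z:\Lambda(z)\succeq0\}$ and choose $z_s\in P$ with $\pi(z_s)=y^s$. Let $W$ be the span of the ranges of the matrices $\Lambda(z)$ for $z\in P$. On the affine hull of $P$ the matrix $\Lambda(z)$ is supported on $W$, and at a relative interior point of $P$ it is positive definite on $W$. So Slater's condition holds for the restricted program. For each $G$, duality gives a psd matrix $B_0$ on $W$ and a number $c\ge0$ such that $f_G(\pi(z))=\operatorname{Tr}(\Lambda(z)B_0)+c$ on $P$. Put $A(s)=\Lambda(z_s)\oplus1$ and $B(G)=B_0\oplus c$.

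Now compress all these matrices to the span of the ranges of the $A(s)$, which has some dimension $r'\le r+1$. Let $\bar A$ be a convex combination of the $A(s)$ with the largest determinant. It is invertible. After replacing $A(s)$ by $\bar A^{-1/2}A(s)\bar A^{-1/2}$ and $B(G)$ by $\bar A^{1/2}B(G)\bar A^{1/2}$, we may assume that $\bar A=I$. The derivative of $\ln\det((1-\theta)I+\theta A(s))$ at $\theta=0$ is $\operatorname{Tr}A(s)-r'$, and by maximality it is not positive. Finally, $\operatorname{Tr}B(G)=\operatorname{Tr}(\bar AB(G))$ is a convex combination of the numbers $f_G(y^s)$. ∎

### 2.2 Functions on the cube

Let $V$ be a finite set of *sites* and $E$ a finite set of *coordinates*. Each coordinate has a non-empty *scope* contained in $V$. For $T\subseteq E$, let $V(T)$ be the union of the scopes of its members, and let $v(T)=|V(T)|$. For $U\subseteq V$, let $E(U)$ be the set of coordinates whose scope lies in $U$. Let $\kappa(d)$ be the largest size of a set $T$ with $v(T)\le d$. A *$\rho$-random* subset of $V$ contains each site independently with probability $\rho$.

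We give $\{-1,1\}^E$ the uniform distribution. In the main example $V=[n]$ and $E$ is the set of pairs of vertices, each pair being its own scope. A graph is then a point $G$ with $G_e=1$ exactly on its edges, the distribution is $\mathscr G(n,1/2)$, and $\kappa(d)\le d^2/2$.

A matrix-valued function $F$ on the cube has a Fourier expansion $F=\sum_T\widehat F(T)\chi_T$, where $\chi_T(G)=\prod_{e\in T}G_e$. Its *degree* is the largest $v(T)$ with $\widehat F(T)\ne0$. Thus degree counts sites, and it is subadditive under products. We write
$$\|F\|_q=(\mathbb E\|F(G)\|^q)^{1/q},\qquad\langle D,F\rangle=\mathbb E\operatorname{Tr}(D(G)F(G)).$$
The operator $\Pi_U$ averages over the coordinates outside $E(U)$. It keeps exactly the Fourier terms with $V(T)\subseteq U$.

We use the hypercontractive inequality [16, Chapter 9]: for real $q\ge2$,
$$\|F\|_q^2\le\sum_T(q-1)^{|T|}\|\widehat F(T)\|^2. \tag{1}$$
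The matrix case follows from the scalar case by applying the triangle inequality in $L^{q/2}$ to the sum of the squared entries.

### 2.3 Pseudo-densities

A function $D$ whose values are symmetric matrices is a *pseudo-density of level $d$ on $U$* if it depends only on the coordinates in $E(U)$, and $\langle D,F^2\rangle\ge0$ for every function $F$ of degree at most $d$ whose values are symmetric matrices.

Examples arise by truncation. Let $\mu$ be a probability density on the cube that depends only on $E(U)$, let $\mu'$ consist of its Fourier terms with $v(T)\le2d$, and let $A$ be a fixed psd matrix. If $F$ has degree at most $d$, then
$$\langle\mu'A,F^2\rangle=\mathbb E[\mu\operatorname{Tr}(AF^2)]\ge0 .$$
So $\mu'A$ is a pseudo-density of level $d$ on $U$, and so is any average of such functions.

## 3 From Positive Matrices to Low-Degree Squares

By definition, a pseudo-density has non-negative inner product with squares of low degree. The goal of this section is to show that a pseudo-density on a small random set has, on average, almost non-negative inner product with every bounded psd-valued function.

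**Lemma 2.** *Let $d\ge0$ and $t\ge2$ be integers, and let $0<\rho\le1/4$. For each $U\subseteq V$ let $D_U$ be a pseudo-density of level $d$ on $U$, all of the same order. Let $U$ be $\rho$-random, and put $\Gamma=(\mathbb E_U\|D_U\|_4^2)^{1/2}$. Then every function $B$ whose values are psd matrices of that order and of trace at most $1$ satisfies*
$$\mathbb E_U\langle D_U,B\rangle\ \ge\ -\Gamma\left(2^{-t/2}+2t\,3^{\kappa(d)/2}(4t\rho)^{(d+1)/2}\right).$$

The order of the matrices does not appear in the bound, and $B$ may have any degree. We decompose $B$ into $t$ squares and a remainder. The first error term accounts for the remainder, and the second for the high-degree parts of the squares.

### 3.1 The variance of a square root

For a random symmetric matrix $X$ taking finitely many values, let
$$\operatorname{Var}X=\mathbb E[X^2]-(\mathbb EX)^2=\mathbb E[(X-\mathbb EX)^2].$$
This matrix is psd. The following inequality makes the remainder shrink.

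**Lemma 3.** *If $X$ takes psd values, then $\|\operatorname{Var}X\|^2\le\frac12\,\mathbb E\|X^2\|^2$.*

*Proof.* We first recall that any two psd matrices $X$ and $C$ satisfy
$$\|(X-C)^2\|\le\|X^2-C^2\|. \tag{2}$$
The argument is that of Powers and Størmer [19]. Let $u$ be a unit eigenvector of $X-C$ with eigenvalue $\theta$. Since $X^2-C^2=(X-C)X+C(X-C)$, we have
$$u^{\mathrm T}(X^2-C^2)u=\theta\,u^{\mathrm T}(X+C)u .$$
Also $u^{\mathrm T}(X+C)u\ge|u^{\mathrm T}(X-C)u|=|\theta|$. So in an orthonormal eigenbasis of $X-C$, each diagonal entry of $X^2-C^2$ is at least as large in absolute value as the corresponding eigenvalue of $(X-C)^2$. This proves (2).

Now let $Y=\mathbb E[X^2]$ and $C=Y^{1/2}$. From $0\preceq\operatorname{Var}X\preceq Y$ we get $\|\operatorname{Var}X\|^2\le\|Y\|^2$. On the other hand,
$$\mathbb E[(X-C)^2]=\operatorname{Var}X+(\mathbb EX-C)^2\succeq\operatorname{Var}X .$$
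Hence, by convexity and (2),
$$\|\operatorname{Var}X\|^2\le\mathbb E\|(X-C)^2\|^2\le\mathbb E\|X^2-Y\|^2 .$$
Adding the two bounds gives $2\|\operatorname{Var}X\|^2\le\|Y\|^2+\mathbb E\|X^2-Y\|^2=\mathbb E\|X^2\|^2$. ∎

### 3.2 The construction

We generate $U$ in stages. Let $U_0=V$. For $0\le i<t$, form $U_{i+1}$ by keeping each site of $U_i$ independently with probability $1-1/t$. Then form $U$ by keeping each site of $U_t$ independently with probability $\rho(1-1/t)^{-t}$. This number is at most $4\rho\le1$, and the resulting set $U$ is $\rho$-random.

Put $R_0=B$. For $0\le i<t$ define
$$X_i=R_i^{1/2},\qquad F_i=\Pi_{U_{i+1}}X_i,\qquad R_{i+1}=\Pi_{U_{i+1}}R_i-F_i^2,$$
where squares and square roots are taken pointwise. The function $R_{i+1}$ is the variance of $X_i$ conditional on the coordinates in $E(U_{i+1})$. So it is psd-valued, and the definition makes sense. Note that $R_i$ and $X_i$ are determined by $U_0,\dots,U_i$.

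Since $R_{i+1}\preceq\Pi_{U_{i+1}}R_i$, induction gives $\operatorname{Tr}R_i\le1$ everywhere. Therefore, for every $G$,
$$\|X_i(G)\|\le1\quad\text{and}\quad\|F_i(G)\|\le1. \tag{3}$$
Lemma 3, applied conditionally, gives $\|R_{i+1}\|_2^2\le\frac12\|R_i\|_2^2$. As $\|R_0\|_2\le1$, we get
$$\|R_t\|_2\le2^{-t/2}. \tag{4}$$
Finally, $D_U$ depends only on coordinates in $E(U)\subseteq E(U_{i+1})$, so $\langle D_U,R_i\rangle=\langle D_U,\Pi_{U_{i+1}}R_i\rangle$. Telescoping gives
$$\langle D_U,B\rangle=\sum_{i=0}^{t-1}\langle D_U,F_i^2\rangle+\langle D_U,R_t\rangle. \tag{5}$$

### 3.3 Bounding the degree

Write $F_i=P_i+H_i$, where $P_i$ consists of the Fourier terms of $F_i$ with $v(T\cap E(U))\le d$. The part $H_i$ is small for a simple reason. A term on many sites is unlikely to survive the step from $U_i$ to $U_{i+1}$, and a term on few sites is unlikely to have more than $d$ of them in $U$.

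**Lemma 4.** *For $0\le i<t$ we have $\mathbb E\|H_i\|_2^2\le(4t\rho)^{d+1}$, where the expectation is over $U_1,\dots,U_t,U$.*

*Proof.* Fix $U_0,\dots,U_i$, and with them $X_i$. A term $\widehat X_i(T)\chi_T$ occurs in $H_i$ only if $V(T)\subseteq U_{i+1}$ and $|V(T)\cap U|>d$. Let $j=v(T)$, and assume $j>d$. A site of $U_{i+1}$ lies in $U$ with probability at most $4\rho$, independently of the other sites. So the event has probability at most
$$\left(1-\frac1t\right)^{j}\binom j{d+1}(4\rho)^{d+1}\le(4t\rho)^{d+1}\binom j{d+1}\left(\frac1t\right)^{d+1}\left(1-\frac1t\right)^{j-d-1}.$$
The last three factors form a binomial probability, so their product is at most $1$. The claim follows from Parseval's identity, since $\sum_T\|\widehat X_i(T)\|^2\le1$ by (3). ∎

*Proof of Lemma 2.* Fix all the random sets, and fix values for the coordinates outside $E(U)$. As a function of the remaining coordinates, $P_i$ is the orthogonal projection of $F_i$ onto the functions of degree at most $d$. Its values are symmetric, so its square has non-negative inner product with $D_U$. By (3) its $L^2$ norm is at most $1$, and so by (1) its $L^4$ norm is at most $3^{\kappa(d)/2}$. Averaging over the coordinates that were fixed gives
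$$\langle D_U,P_i^2\rangle\ge0,\qquad\|P_i\|_4\le3^{\kappa(d)/2}.$$

We have $F_i^2-P_i^2=F_iH_i+H_iP_i$, and the Frobenius norm is submultiplicative. Hölder's inequality with exponents $4,4,2$ therefore gives
$$\langle D_U,F_i^2\rangle\ge-\|D_U\|_4\,(\|F_i\|_4+\|P_i\|_4)\,\|H_i\|_2\ge-2\cdot3^{\kappa(d)/2}\,\|D_U\|_4\|H_i\|_2 .$$
By (4) we also have $\langle D_U,R_t\rangle\ge-2^{-t/2}\|D_U\|_4$. Substitute these bounds in (5) and average over the random sets. The Cauchy–Schwarz inequality and Lemma 4 give the result. ∎

## 4 From Planted Cliques to Pseudo-Densities

In this section $S$ is a uniformly random $k$-subset of $[n]$, and $G\sim\mathscr G(n,1/2)$ is independent of $S$. Call a triple of integers $(n,k,r)$ *admissible* if
$$r\ge n\ge2\quad\text{and}\quad1\le k\le\sqrt n\,2^{-25\sqrt{\log r}}.$$
We construct a signed weight on pairs $(S,G)$. To a small semidefinite program it looks like a distribution in which $G$ is a typical graph and $S$ is a clique of $G$.

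**Lemma 5.** *For every admissible $(n,k,r)$ there is a real function $L(S,G)$ with the following properties.*

1. *If $\mathcal G$ is a set of graphs of probability $p\ge1/r$, then $\mathbb E[L(S,G)\mathbf 1_{\mathcal G}(G)]\ge p/2$.*
2. *Let $e$ be a pair of vertices. Let $a(S)$ and $b(G)$ take values in $[-1,1]$, with $a(S)=0$ unless $e\subseteq S$, and $b(G)=0$ unless $e$ is a non-edge of $G$. Then $|\mathbb E[L(S,G)a(S)b(G)]|\le r^{-6}$.*
3. *If $A(S)$ and $B(G)$ are psd matrices of a common order and of trace at most $1$, then $\mathbb E[L(S,G)\operatorname{Tr}(A(S)B(G))]\ge-3r^{-6}$.*

### 4.1 The truncated likelihood ratio

Let $d=\lceil\sqrt{\log r}\,\rceil$. Admissibility gives $\log n\ge50\sqrt{\log r}\ge50\sqrt{\log n}$. Hence
$$d\ge50,\qquad n\le r\le2^{d^2},\qquad k^2/n\le2^{-25d}. \tag{6}$$
The density of a random graph with a clique planted on $S$ is $\prod_{e\in E(S)}(1+G_e)=\sum_{T\subseteq E(S)}\chi_T(G)$. Following [2], we truncate it and define
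$$L(S,G)=\sum_{T\subseteq E(S),\ v(T)\le2d}\chi_T(G).$$

One estimate serves for all three properties. Let $U\subseteq[n]$ have $u\ge k$ elements. A random $k$-subset of $U$ contains a given $j$-subset with probability at most $(k/u)^j$. There are at most $u^j$ such subsets $J$, and $\sum_{T\subseteq E(J)}3^{|T|}\le2^{j^2}$ for each of them. Thus, for $j\le2d$,
$$\sum_{T\subseteq E(U),\ v(T)=j}3^{|T|}\Pr_{S\subseteq U}[V(T)\subseteq S]^2\le\left(2^{2d}k^2/u\right)^j. \tag{7}$$
When $U=[n]$, the right-hand side is at most $2^{-23dj}$ by (6).

### 4.2 Mass and constraints

For property 1, write $\mathbb E_SL(S,\cdot)=1+\sum_{j=1}^{2d}Z_j$, where $Z_j$ collects the terms with $v(T)=j$. By (7), $\|Z_j\|_2\le2^{-11dj}$. Put $q=4d/j\ge2$. The terms of $Z_j$ have $|T|\le j^2/2$, and $q-1\le2^q$. So (1) gives
$$\|Z_j\|_q\le2^{qj^2/4}\|Z_j\|_2\le2^{-10dj}.$$
Moreover $p^{-1/q}\le r^{1/q}\le2^{dj/4}$. By Hölder's inequality,
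$$\mathbb E[\mathbf 1_{\mathcal G}|Z_j|]\le p^{1-1/q}\|Z_j\|_q\le p\,2^{-9dj}.$$
The sum over $j$ is less than $p/2$, which proves property 1.

For property 2, only pairs $(S,G)$ with $e\subseteq S$ and $G_e=-1$ contribute. For these, $\chi_{T\cup\{e\}}(G)=-\chi_T(G)$ whenever $e\notin T$. The terms of $L$ therefore cancel in pairs, except for those with
$$e\notin T\quad\text{and}\quad v(T)\le2d<v(T\cup\{e\}).$$
All of these have $v(T)\in\{2d-1,2d\}$. So the expectation equals $\mathbb E_G[b(G)h(G)]$, where $h=\sum_Tc_T\chi_T$ is a sum over such sets $T$, and
$$|c_T|=\left|\mathbb E_S[a(S)\mathbf 1_{V(T)\subseteq S}]\right|\le\Pr[V(T)\subseteq S].$$
By (7), $\|h\|_2^2\le2\cdot2^{-23d(2d-1)}\le2^{-12d^2}\le r^{-12}$. Property 2 follows from the Cauchy–Schwarz inequality.

### 4.3 Positivity

For property 3 we choose $S$ in two steps: first a random set $U$, then a $k$-subset of $U$. Since $k$ is well below $\sqrt n$, it is still below $\sqrt{|U|}$, and (7) remains useful inside $U$.

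Let $\rho=2^{-20d}$ and $t=14d^2$. Call $U$ *large* if $|U|\ge\rho n/2$. By (6) we have $\rho n\ge2^{5d}$, so Chebyshev's inequality shows that a $\rho$-random set is large with probability $w\ge1/2$. A large set satisfies
$$2^{2d}k^2/|U|\le2^{1-3d}\le1/2,$$
and in particular $|U|\ge k$. For large $U$ define
$$D_U(G)=\mathbb E_{S\subseteq U}[L(S,G)A(S)],$$
and for all other $U$ put $D_U=0$. By Section 2.3, each $D_U$ is a pseudo-density of level $d$ on $U$.

For large $U$, since $\|A(S)\|\le1$, we have $\|\widehat D_U(T)\|\le\Pr_{S\subseteq U}[V(T)\subseteq S]$. So (1) and (7) give $\|D_U\|_4^2\le\sum_{j\ge0}2^{-j}=2$, and hence $\Gamma\le\sqrt2$.

As $d\ge50$, we have $4t\rho\le2^{-18d}$ and $2t\,3^{\kappa(d)/2}\le2^{2d^2}$. The bracket in Lemma 2 is therefore at most
$$2^{-7d^2}+2^{2d^2}2^{-9d^2}\le2^{-6d^2}\le r^{-6}.$$
By symmetry, a random $k$-subset of a random large set is a uniformly random $k$-subset of $[n]$. Consequently
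$$w\;\mathbb E[L(S,G)\operatorname{Tr}(A(S)B(G))]=\mathbb E_U\langle D_U,B\rangle\ge-\sqrt2\,r^{-6}.$$
Dividing by $w$ gives property 3 and completes the proof of Lemma 5. ∎

## 5 Results and Applications

We first prove the main theorem and state it in two other forms. We then show that its parameters are optimal. Finally we apply Lemma 2 to a second problem.

### 5.1 The Planted Clique Problem

We allow each non-edge to force many variables to zero, as happens in the hierarchies. A *relaxation of $k$-clique* on $[n]$ is a convex set $K\subseteq\mathbb R^m$ together with a pair of vertices $e(i)$ for each $i\in[m]$, subject to one condition. For every $k$-set $S$, the set $K$ contains a point $y^S\in[-1,1]^m$ such that $y^S_i=0$ whenever $e(i)\not\subseteq S$. Writing $e\notin G$ when $e$ is a non-edge, the *margin* of $K$ on $G$ is
$$\operatorname{mar}_K(G)=\inf_{y\in K}\ \sum_{i\,:\,e(i)\notin G}|y_i| .$$
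The margin is zero if $G$ has a $k$-clique, so a positive margin is a refutation. In the basic example there is one variable for each pair, and $y^S$ is the incidence vector of $E(S)$. For a level of the Sherali–Adams or Lasserre hierarchy, one takes a copy of the moment variable $y_I$ for each pair contained in $I$.

**Theorem 1.** *Let $r\ge n\ge2$ and $1\le k\le\sqrt n\,2^{-25\sqrt{\log r}}$. Let $K\subseteq\mathbb R^m$, with $m\le r^2$, be a relaxation of $k$-clique on $[n]$ that has a lift of size $r$. Then*
$$\Pr_{G\sim\mathscr G(n,1/2)}\left[\operatorname{mar}_K(G)>1/r\right]\le1/r .$$

*Proof.* Let $\mathcal G$ be the set of graphs with margin greater than $1/r$, and suppose that its probability exceeds $1/r$. Take $G\in\mathcal G$. The projection of $K$ onto the variables with $e(i)\notin G$ is convex and misses the open $\ell_1$-ball of radius $1/r$. By separation there are $\lambda_i(G)\in[-1,1]$, equal to zero unless $e(i)\notin G$, such that
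$$f_G(y)=\sum_i\lambda_i(G)y_i-1/r$$
is non-negative on $K$. We have $f_G(y^S)\le r^2$. Lemma 1 gives psd matrices $A(S)$ and $B(G)$ with $\operatorname{Tr}A(S)\le2r$ and $\operatorname{Tr}B(G)\le r^2$ that factorize these values. Put $B(G)=0$ and $\lambda_i(G)=0$ for $G\notin\mathcal G$. Then, for all $S$ and $G$,
$$\operatorname{Tr}(A(S)B(G))=\sum_{i=1}^m y_i^S\lambda_i(G)-\frac1r\mathbf 1_{\mathcal G}(G).$$

Multiply by the function $L$ of Lemma 5 and take expectations. By property 3, the left side is at least $-2r^3\cdot3r^{-6}=-6r^{-3}$. By properties 2 and 1, the right side is at most $r^{-4}-\frac12r^{-2}$. These bounds are incompatible for $r>14$, and admissibility forces $r$ to be larger than that. ∎

For fixed $\epsilon>0$, large $n$ and $k\le n^{1/2-\epsilon}$, we may take $r=\lfloor n^{(\epsilon/25)^2\log n}\rfloor$. For $r=n^{O(1)}$, we may take $k=n^{1/2-o(1)}$.

**Integrality gaps.** In the usual encoding of maximum clique for extended formulations [4], the graph appears only in the objective. Up to a normalization of the penalty, the objective is
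$$\operatorname{obj}_G(y)=\sum_{v\in[n]}y_v-\sum_{e\notin G}y_e .$$
Its maximum over the points $(\mathbf 1_S,\mathbf 1_{E(S)})$, for $S\subseteq[n]$, is the clique number of $G$. This is $O(\log n)$ for almost all graphs.

**Corollary 1.** *Let $(n,k,r)$ be admissible. Suppose that $K$ contains all the points $(\mathbf 1_S,\mathbf 1_{E(S)})$ and has a lift of size $r$. Then $\sup_{y\in K}\operatorname{obj}_G(y)\ge k-1/r$ with probability at least $1-1/r$.*

*Proof.* Intersect $K$ with the hyperplane $\sum_vy_v=k$, project onto the variables $y_e$, and apply Theorem 1. ∎

**Programs that recognize graphs.** In the model of [1], a graph is accepted if its $0$-$1$ adjacency vector $x^G$ lies in the projection of a lift. Call $Q\subseteq[0,1]^E$ *monotone* if increasing coordinates within $[0,1]$ never leads out of $Q$.

**Corollary 2.** *Let $(n,k,r)$ be admissible. Suppose that $Q$ is monotone, has a lift of size $r$, and contains $x^H$ for every graph $H$ with a $k$-clique. Then, with probability at least $1-1/r$, the $\ell_1$-distance from $x^G$ to $Q$ is at most $1/r$.*

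*Proof.* The set $Q$ is a relaxation of $k$-clique with one variable for each pair. Given $y\in Q$, raise $y_e$ to $1$ on the edges of $G$. The new point lies in $Q$, and its distance from $x^G$ is $\sum_{e\notin G}y_e$. So the distance from $x^G$ to $Q$ is at most $\operatorname{mar}_Q(G)$. ∎

Some restriction of this kind is unavoidable at present. If $\mathrm P=\mathrm{NP}$, then the graphs with a $k$-clique are recognized exactly by linear programs of polynomial size [20].

### 5.2 Matching Upper Bounds

The threshold $\sqrt n$ cannot be raised. Let $K$ consist of the off-diagonal entries of the psd matrices $Y$ of order $n$ that have trace $k$ and entry sum $k^2$. This is a relaxation of $k$-clique with a lift of size $n$. Let $M$ be the $\pm1$ adjacency matrix of $G$, with zero diagonal. With probability $1-o(1)$ its spectral norm is at most $3\sqrt n$, and then every $y\in K$ satisfies
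$$4\sum_{e\notin G}y_e=k^2-k-\operatorname{Tr}(MY)\ge k(k-1-3\sqrt n).$$
So the margin is at least $1$ when $k\ge4\sqrt n$ and $n$ is large.

The size bound cannot be raised either, apart from the constant in the exponent. Let $\ell=\lceil3\log n\rceil$, and let $K$ be the set of vectors that dominate a convex combination of incidence vectors of $\ell$-cliques. It has a linear lift of size $n^{O(\log n)}$, and it is a relaxation of $k$-clique for every $k\ge\ell$. Almost no graph has an $\ell$-clique, so the margin is almost always at least $1$.

### 5.3 Random Cubic Forms

Let $E=[n]^3$. For $e=(a,b,c)$ and $x\in\{-1,1\}^n$ write $x^e=x_ax_bx_c$. For uniformly random $G\in\{-1,1\}^E$, the maximum of $\sum_eG_ex^e$ is $O(n^2)$ with high probability, by a union bound. This is the dense version of random 3-XOR. A constant level of the Lasserre hierarchy certifies an upper bound of $n^{9/4}(\log n)^{O(1)}$ [12], and lower bounds for that hierarchy appear in [11]. We show that no relaxation of polynomial size improves on this by more than a polylogarithmic factor.

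**Theorem 2.** *There is a constant $c>0$ such that the following holds for all large $n$ and all $n\le r\le2^{\sqrt n}$. Suppose that $K\subseteq\mathbb R^E$ contains $(x^e)_{e\in E}$ for every $x\in\{-1,1\}^n$ and has a lift of size $r$. Then, with probability at least $1-1/\log r$,*
$$\sup_{y\in K}\sum_eG_ey_e\ \ge\ c\,\frac{n^{9/4}}{(\log r)^{3/4}} .$$

In particular, a constant integrality gap on most instances requires size $2^{\Omega(n^{1/3})}$.

*Proof.* Let each coordinate be its own site, so that $\kappa(d)\le d$. Put
$$t=\lceil10\log r\rceil,\quad\rho=\frac1{96t},\quad\nu=27\sqrt t\,n^{3/2},\quad\lambda=(6\rho\nu)^{-1/2},\quad\beta=\rho\lambda .$$
For large $n$ we have $\lambda\le1$ and $\beta^2n^3\ge1$. Also $\beta n^3=\Theta(n^{9/4}t^{-3/4})$.

Write $x^T=\prod_{e\in T}x^e$, and let $x$ be uniformly random. For $1\le j\le3t$, the number of $j$-sets $T$ for which $x^T$ equals a given multilinear monomial $g(x)$ is at most
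$$\frac1{j!}\,\mathbb E_x\left[g(x)(x_1+\dots+x_n)^{3j}\right]\le\left(\frac3j\right)^j(3jn)^{3j/2}\le\nu^j, \tag{8}$$
where the moment is bounded by (1).

Let $\mathcal G$ be the set of instances on which the supremum is at most $\beta n^3/2$. Suppose that it has probability $p\ge36\rho$. Since $36\rho<1/\log r$, it suffices to reach a contradiction. Lemma 1 gives psd matrices with $\operatorname{Tr}A(x)\le2r$ and $\operatorname{Tr}B(G)\le2n^3$, with $B=0$ outside $\mathcal G$, such that
$$\operatorname{Tr}(A(x)B(G))=\mathbf 1_{\mathcal G}(G)\Big(\beta n^3/2-\sum_eG_ex^e\Big). \tag{9}$$

Truncating the densities $\prod_{e\in U}(1+\lambda x^eG_e)$ gives pseudo-densities of level $t$ on $U$, namely
$$D_U=\sum_{T\subseteq U,\ |T|\le2t}\lambda^{|T|}\,\mathbb E_x[x^TA(x)]\,\chi_T .$$
By (1), (8) and Parseval's identity in $x$,
$$\Gamma^2\le\mathbb E_x\|A(x)\|^2\sum_{j\ge0}(3\rho\lambda^2\nu)^j\le8r^2 .$$
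With $d=t$ and $4t\rho=1/24$, the bracket in Lemma 2 is at most $2\cdot2^{-t/2}\le2r^{-5}$. Hence
$$\mathbb E_U\langle D_U,B\rangle\ge-2n^3\cdot3r\cdot2r^{-5}\ge-12/r. \tag{10}$$

We now compute the same quantity from (9). Let $L(x,G)=\sum_{|T|\le2t}\beta^{|T|}x^T\chi_T(G)$, so that $\mathbb E_UD_U=\mathbb E_x[L(x,\cdot)A(x)]$. Define
$$Z(G)=\mathbb E_xL(x,G),\qquad W(G)=\frac1{\beta n^3}\,\mathbb E_x\Big[L(x,G)\sum_eG_ex^e\Big].$$
Both functions have constant term $1$. Their other Fourier terms are indexed by sets $T$ with $x^T\equiv1$ and $|T|=j\le2t+1$. The coefficient of such a term in $Z$ lies in $[0,\beta^j]$. In $W$ it is non-negative and at most
$$\frac{j\beta^{j-1}+n^3\beta^{j+1}}{\beta n^3}\le(j+1)\beta^j .$$
Since $\beta^2\nu=\rho/6$, it follows from (8) that $\|Z-1\|_2^2$ and $\|W-1\|_2^2$ are both at most $\sum_{j\ge1}(j+1)^2(\rho/6)^j\le\rho$. Therefore
$$\mathbb E_U\langle D_U,B\rangle=\beta n^3\,\mathbb E\left[\mathbf 1_{\mathcal G}\left(\frac Z2-W\right)\right]\le\beta n^3\left(-\frac p2+\frac32\sqrt{p\rho}\right)\le-\frac p4\le-\frac3{32t}.$$
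This contradicts (10) once $r>128t$, which holds for large $n$. ∎

## 6 Concluding Remarks

Theorem 1 shows that the limits of the Lasserre hierarchy on planted clique are shared by all semidefinite relaxations of comparable size. Symmetry, which by [1] does not restrict linear programs on random graphs, plays no part. The proof uses only that the graph acts on a fixed convex set by switching variables off, and that the refutation has a margin that is not extremely small.

The first open question is whether the margin is needed. Our method does not reach margins below $n^{-\Theta(\log n)}$, because the truncated likelihood ratio satisfies the non-edge constraints only to that accuracy. A bound for all positive margins would apply to every monotone program in the recognition model of [1].

A second question concerns the factor $2^{O(\sqrt{\log r})}$ in Theorem 1. It comes from the number of graphs on $2d$ vertices, and it is present in [2] as well. We do not know whether a polynomial-size relaxation can refute cliques of size $\sqrt n/\log n$. For linear relaxations the true threshold may lie well above $\sqrt n$.

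Finally, Lemma 2 applies whenever the planted structure can be confined to a random subset of the sites while the low-degree moments stay bounded. This costs at least a logarithmic factor in the strength of the signal. The method therefore does not settle problems whose thresholds are determined up to a constant. Nor does it directly cover the refutation of sparse random 3-SAT, where the planted assignment must satisfy every clause. Both would be natural targets for a sharper form of the lemma.
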